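\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Crystallographic Pinning in Every Rational Direction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the directions in which crystallographic pinning occurs for bistable reaction diffusion equations on $\Z^d$. For every normal family of nonlinearities and every symmetric positive coupling of finite range, it occurs in a given direction if and only if that direction is rational and its pinning interval is more than a point. No genericity is assumed. We then show that the pinning interval in a rational direction is always more than a point when the nonlinearity is an entire function. Thus for the cubic nonlinearity on $\Z^2$, at any coupling strength, the pinning thresholds jump at every rational direction and are continuous at every irrational one. Hoffman and Mallet-Paret had obtained the jump in the horizontal and vertical directions under a generic condition. The proofs rest on an action of $\Z^d$ on an interval, and on a maximum principle for complex standing waves.
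\end{abstract}

\section{Introduction}

Our subject is the dependence of propagation failure on direction, for lattice differential equations of the form
\begin{equation}\label{lde}
\dot u(n)=(\Delta u)(n)-f(u(n),a),\qquad
(\Delta u)(n)=\sum_{k\in\K}J_k\bigl(u(n+k)-u(n)\bigr),\qquad n\in\Z^d.
\end{equation}
Here $d\ge2$, the finite set $\K=-\K\subseteq\Z^d\setminus\{0\}$ generates $\Z^d$, and $J_k=J_{-k}>0$. We put $J=\sum_kJ_k$, and write $|n|$ for the least number of elements of $\K$ with sum $n$. The main example is the five-point laplacian on $\Z^2$, multiplied by any positive constant.

As in \cite{HMP}, we take $f$ to be a {\bf normal family}. This means that $f:[-1,1]\times(-1,1)\to\R$ is $C^2$ and satisfies
\begin{equation}\label{normal}
\begin{gathered}
f(\pm1,a)=f(a,a)=0,\qquad f'(\pm1,a)>0,\qquad f'(a,a)<0,\\
f(u,a)>0\text{ on }(-1,a),\qquad f(u,a)<0\text{ on }(a,1),\qquad D_af(u,a)>0\text{ for }|u|<1,
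\end{gathered}
\end{equation}
where a prime denotes the derivative in $u$. The standard example is the cubic $(u^2-1)(u-a)$. There is exactly one {\bf balanced value} $a_0\in(-1,1)$, defined by
$$\int_{-1}^1f(u,a_0)\,du=0.$$

By a {\bf front} we mean a nondecreasing right-continuous function $\phi:\R\to[-1,1]$ with $\phi(\pm\infty)=\pm1$. Given a direction $\nu\in\R^d\setminus\{0\}$, the traveling wave $u(n,t)=\phi(n\cdot\nu-ct)$ solves \eqref{lde} when
\begin{equation}\label{wp}
-c\phi'=\Delta_\nu\phi-f(\phi,a),\qquad
(\Delta_\nu\phi)(\xi)=\sum_{k\in\K}J_k\bigl(\phi(\xi+k\cdot\nu)-\phi(\xi)\bigr).
\end{equation}
We rely on the following theorem of Mallet-Paret \cite[Theorem 2.1]{MP99}. \emph{For each $a$ and $\nu$ there is exactly one number $c=c(a,\nu)$ for which \eqref{wp} has a nondecreasing solution on $\R$ with limits $\pm1$ at $\pm\infty$, and $c(a,\nu)$ is continuous in $a$.} If $c\ne0$ the solution is $C^1$. If $c=0$ it may have jumps. Its right-continuous version is then a front which solves \eqref{wp} at every $\xi$, and we call such a front a {\bf standing wave}.

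The set of $a$ with $c(a,\nu)=0$ is a compact interval $[a_-(\nu),a_+(\nu)]$ containing $a_0$ (see Lemma \ref{basic}), called the {\bf pinning interval}. It is unchanged when $\nu$ is multiplied by a positive number. For unit vectors $\nu'\ne\nu$ one has the semicontinuity
\begin{equation}\label{cp}
\limsup_{\nu'\to\nu}a_+(\nu')\le a_+(\nu),\qquad \liminf_{\nu'\to\nu}a_-(\nu')\ge a_-(\nu).
\end{equation}

\medskip\noindent{\bf Definition.} {\bf Crystallographic pinning} occurs in the direction $\nu$ if at least one of the inequalities \eqref{cp} is strict.
\medskip

Cahn, Mallet-Paret and Van Vleck \cite{CMV} computed $a_\pm$ on $\Z^2$ for the piecewise linear sawtooth nonlinearity, and found them discontinuous exactly at the rational directions. The analogous computation on the hexagonal lattice is in \cite{FLLW}. Mallet-Paret \cite{MPCP} showed that the jumps at rational directions persist for nonlinearities close to the sawtooth. The closest work to ours is that of Hoffman and Mallet-Paret \cite{HMP}, who treated general normal families on $\Z^2$ in the horizontal and vertical directions. They assume that the monotone standing sequence at $a=a_+$ is unique up to shifts (their Condition A), and that a quadratic coefficient on an associated center manifold is nonzero (their Condition B). They also prove that these conditions are generic. For the cubic, they cite numerical evidence of crystallographic pinning along the axes.

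Our aim is to remove both conditions, to treat all directions, and to settle the case of the cubic. Let
$$\Lambda(\nu)=\{n\in\Z^d\;|\;n\cdot\nu=0\},$$
and let $\Lambda(\nu)^\perp\subseteq\R^d$ be its orthogonal complement. We call $\nu$ {\bf resonant} if $\Lambda(\nu)\ne\{0\}$, and {\bf rational} if it is a multiple of an integer vector. For $d=2$ these notions coincide. Our main results are the following.

\begin{theorem}\label{main}
Let $f$ be any normal family, let $\nu$ be a unit vector, and put $\Lambda=\Lambda(\nu)$.
\begin{itemize}
\item[(i)] We have $a_\pm(\nu')\to a_\pm(\nu)$ as $\nu'\to\nu$ within $\Lambda^\perp$. In particular, $a_\pm$ are continuous at every nonresonant direction.
\item[(ii)] If $\nu$ is resonant and $a_+(\nu)>a_0$, then
$$\limsup_{\nu'\to\nu,\ \nu'\notin\Lambda^\perp}a_+(\nu')<a_+(\nu).$$
The corresponding statement holds for $a_-$ if $a_-(\nu)<a_0$.
\item[(iii)] The pair $(a_-,a_+)$ is discontinuous at $\nu$ if and only if $\nu$ is resonant and $a_-(\nu)<a_+(\nu)$. Crystallographic pinning occurs in the direction $\nu$ if and only if $\nu$ is rational and $a_-(\nu)<a_+(\nu)$, and then both inequalities in \eqref{cp} are strict.
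\end{itemize}
\end{theorem}

\begin{theorem}\label{entire}
Suppose that $f(\cdot,a_0)$ is the restriction of an entire function, for instance a polynomial. Then
$$a_-(\nu)<a_0<a_+(\nu)\qquad\text{for every rational }\nu,$$
and so crystallographic pinning occurs in exactly the rational directions.

More generally, suppose that $f(\cdot,a_0)$ is the restriction of a meromorphic function $F$ on $\C$, and that $a_-(\nu)=a_+(\nu)$ for some rational $\nu$. Put $\kappa=\sum_{k\cdot\nu\ne0}J_k$. Then $\im(F(z)+\kappa z)\ge0$ whenever $\im z>0$ and $z$ is not a pole.
\end{theorem}

\begin{theorem}\label{generic}
Fix a normal family $f_0$, and let $C^2_+$ be the set of strictly positive functions in $C^2[-1,1]$, with the $C^2$ topology. For each rational $\nu$, the set of $\gamma\in C^2_+$ for which $\gamma(u)f_0(u,a)$ exhibits crystallographic pinning in the direction $\nu$ is open and dense. Hence, for a residual set of $\gamma$, crystallographic pinning occurs in all rational directions at once.
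\end{theorem}

Two propositions enter the proofs. The first gives a modulus of continuity for $a_\pm$.

\begin{proposition}\label{modulus}
There is a constant $C$, depending only on $f$ and $\Delta$, with the following property. If $N\ge1$ and
\begin{equation}\label{signs}
n\cdot\nu\ge0\ \Longrightarrow\ n\cdot\nu'\ge0\qquad\text{whenever }|n|\le N,
\end{equation}
then $a_+(\nu')\ge a_+(\nu)-C/N$ and $a_-(\nu')\le a_-(\nu)+C/N$.
\end{proposition}

For $d=2$, two directions which are close to $\nu$ and on the same side of it satisfy \eqref{signs} in both orders, with $N$ large. So $a_\pm$ have one-sided limits at every direction. The second proposition identifies the degenerate case.

\begin{proposition}\label{degenerate}
For rational $\nu$ the following are equivalent: {\rm(a)} $a_+(\nu)=a_0$; {\rm(b)} $a_-(\nu)=a_0$; {\rm(c)} there is a continuous standing wave in the direction $\nu$ at $a=a_0$.
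\end{proposition}

A continuous standing wave yields uncountably many monotone standing sequences. Thus Condition A of \cite{HMP} already implies $a_+>a_0$, and Theorem \ref{main} contains the main theorem of that paper.

The degenerate case does occur. Given $\nu$, put $t_k=\tanh(k\cdot\nu)$ and
$$f(u,a)=(u^2-1)(u-a)\sum_{k\in\K}\frac{J_kt_k^2}{1-t_k^2u^2}.$$
This is a normal family with $a_0=0$, and the addition formula shows that $\tanh\xi$ is a standing wave. So the condition $a_-<a_+$ cannot be dropped from Theorem \ref{main}, and entire functions cannot be replaced by rational functions in the first part of Theorem \ref{entire}. Examples of this kind are known on $\Z$; see \cite{Elmer,HPS,HSV}. For the nearest neighbor chain, the absence of pinning in the presence of such a continuum was studied in \cite{HPS}.

Some of our statements have relatives in Aubry--Mather theory. Proposition \ref{modulus} is analogous to Mather's modulus of continuity for the Peierls barrier \cite{Mather,MR}, and to the continuity of the depinning force of Frenkel--Kontorova chains at irrational spacings \cite{WMWQ}. One-sided limits of that force at rational spacings are studied in \cite{BMQ}. When the standing wave equation is a planar map, as it is for the five-point laplacian along the axes and diagonals, the exclusion of (c) for entire nonlinearities is the type of statement given by Ushiki's theorem on saddle connections \cite{Ushiki}. His argument uses that the invariant manifolds are complex curves. This fails in the other rational directions, and our argument is different.

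We outline the proof of Theorem \ref{main}(ii). As in \cite{HMP}, we suppose that there is no jump, and we compare two singular limits: that of standing waves in nearby directions, and that of slowly moving waves in the direction $\nu$. We record the first limit as an action $T$ of $\Z^d$ on $[-1,1]$. Because $a_+(\nu)\ne a_0$, some $\tau\in\Lambda$ must act nontrivially. The second limit is a monotone arc of $\Lambda$-periodic supersolutions. We measure the distance of a point of this arc from the orbits of $T$ by a discrete version of the classical Weierstrass excess function. The excess vanishes at one point of the arc and obeys a Gronwall inequality, which forces $\tau$ to act trivially after all. No center manifold or spectral gap is needed. We obtain no explicit lower bound for the size of the jump. Nor do we decide when $a_-<a_+$ holds in a direction that is not rational.

Section 2 contains comparison arguments, based on the standard sliding method, and the proof of Proposition \ref{modulus}. In Section 3 we construct the arc and prove Proposition \ref{degenerate}. The action is constructed in Section 4. Theorems \ref{main}, \ref{entire} and \ref{generic} are proved in Sections 5, 6 and 7, respectively.

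\section{Comparison of Directions}

Replacing $f(u,a)$ by $-f(-u,-a)$ and $\phi(\xi)$ by $-\phi(-\xi)$ preserves normality, reverses the signs of $a$ and $c$, and turns $a_\pm$ into $-a_\mp$. We therefore prove statements for $a_+$ only.

Given a compact interval $A\subseteq(-1,1)$, choose $r\in(0,\frac12)$ and $0<m\le M$ such that for $a\in A$
\begin{equation}\label{const}
f'\ge m\text{ if }1-2r\le|u|\le1,\qquad D_af\ge m\text{ if }|u|\le1-r,\qquad |f'|,|f''|,|D_af|\le M.
\end{equation}

\begin{lemma}\label{slide}
Let $\psi$ be a continuous front. Let $\phi:\R\to[-1,1]$ be nondecreasing and right-continuous, with $\phi(-\infty)=-1$ and $\phi(\infty)\ge0$.
\begin{itemize}
\item[(i)] If $0<\eta<1$, then after a translation of $\psi$ the function $\psi+\eta-\phi$ is nonnegative and has a zero.
\item[(ii)] If $a,b\in A$ and $\delta\ge0$, and if
$$\Delta_\nu\psi\le f(\psi,a),\qquad \Delta_\nu\phi\ge f(\phi,b)-\delta\qquad\text{on }\R,$$
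then $b-a\le C_0\delta$, where $C_0$ depends only on $r$, $m$ and $M$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $s\mapsto\sup_\xi(\phi(\xi)-\psi(\xi+s))$ is continuous, since $\psi$ is uniformly continuous. Its upper limit at $+\infty$ is at most $0$, and its lower limit at $-\infty$ is at least $1$. So it equals $\eta$ for some $s$. The supremum is then attained, because $\phi-\psi(\cdot+s)$ is upper semicontinuous and has nonpositive limits at $\pm\infty$. This proves (i).

For (ii), assume $b>a$ and apply (i) with $\eta=(b-a)\min\{r/2,m/(2M)\}\le r$. At a zero $\xi$ of $\psi+\eta-\phi$ we have $\Delta_\nu\phi\le\Delta_\nu\psi$. With $x=\psi(\xi)$ this gives
$$f(x+\eta,b)-f(x,a)\le\delta.$$
If $|x|\ge1-r$, the left side is at least $f(x+\eta,b)-f(x,b)\ge m\eta$. If $|x|\le1-r$, it is at least $m(b-a)-M\eta\ge m(b-a)/2$. The claim follows.
\end{proof}

The next lemma collects standard facts, in the uniform version that we need.

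\begin{lemma}\label{basic}
The balanced value $a_0$ exists and is unique. The zero set of $c(\cdot,\nu)$ is a compact interval $[a_-(\nu),a_+(\nu)]$ containing $a_0$, and $c(a,\nu)>0$ for $a>a_+(\nu)$. Moreover $\sup_\nu|a_\pm(\nu)|<1$.
\end{lemma}

\begin{proof}
The integral $I(a)=\int_{-1}^1f(u,a)\,du$ is continuous and strictly increasing. By \eqref{normal} and monotone convergence, it is positive for $a$ near $1$ and negative for $a$ near $-1$. This gives $a_0$.

Suppose $c\ne0$, multiply \eqref{wp} by $\phi'$, and integrate. The terms belonging to $k$ and $-k$ cancel by Fubini's theorem, so $c\int(\phi')^2=I(a)$. Thus $c(a_0,\nu)=0$, and $c$ has the sign of $a-a_0$ wherever it is nonzero. If $c(a,\nu)>0$, the wave $\psi$ at $a$ satisfies $\Delta_\nu\psi\le f(\psi,a)$. Lemma \ref{slide}(ii) with $\delta=0$ then excludes a standing wave at any $b>a$. Together with the symmetric statement, this shows that the zero set is an interval. It is closed in $(-1,1)$ by continuity.

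It remains to exclude standing waves $\phi_j$ with parameters $a_j\to1$ and unit directions $\nu_j\to\nu$. Translate them so that $\xi\phi_j(\xi)\ge0$, and use Helly's theorem to pass to a pointwise limit $\phi$. Outside a countable set we have $\Delta_{\nu_j}\phi_j\to\Delta_\nu\phi$, and so $\Delta_\nu\phi\ge f(\phi,b)$ for every $b<1$. Hence $\Delta_\nu\phi\ge0$ almost everywhere, with strict inequality where $|\phi|<1$. On the other hand,
$$\int_\R\Delta_\nu\phi\,d\xi=\bigl(\phi(\infty)-\phi(-\infty)\bigr)\sum_kJ_k\,k\cdot\nu=0.$$
Therefore $\Delta_\nu\phi=0$ and $\phi(\xi)=\sgn\xi$ almost everywhere. These two statements are incompatible for small negative $\xi$.
\end{proof}

Until Section 7 we fix a compact interval $A\subseteq(-1,1)$ whose interior contains the closure of the union of all the pinning intervals. The constants in \eqref{const} refer to this $A$.

\begin{proof}[\bf Proof of Proposition \ref{modulus}]
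Let $\phi$ be a standing wave in the direction $\nu$ at $a_*=a_+(\nu)$. Put $\eps=2/(N+1)$ and
$$x_i=\min\{\xi\;|\;\phi(\xi)\ge-1+i\eps\},\qquad 1\le i\le N.$$
If $x<x_1$ then $\phi(x)-\eps<-1$. Otherwise $\phi(x)-\eps\le\phi(x_l)$, where $l$ is the largest index with $x_l\le x$.

Form a directed graph on $\{1,\dots,N\}$ as follows. For each $k\in\K$ with $x_l\le x_i+k\cdot\nu$, draw an edge from $i$ to $l$ with label $k$ and weight $k\cdot\nu'$. The labels on a simple cycle add up to a vector $n$ with $|n|\le N$ and $n\cdot\nu\ge0$. By \eqref{signs}, the weight $n\cdot\nu'$ of the cycle is nonnegative. Consequently there is a least weight $\xi_l$ among all walks ending at $l$, the empty walk included. For every edge we have $\xi_l\le\xi_i+k\cdot\nu'$. Define
$$\hat\phi(\xi)=\max\{\phi(x_i)\;|\;\xi_i\le\xi\},$$
with the value $-1$ if there is no such $i$. This is a nondecreasing right-continuous step function, and $\hat\phi(\infty)\ge1-\eps\ge0$.

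Suppose that $\hat\phi(\xi)=\phi(x_i)$ with $\xi_i\le\xi$. By the preceding remarks,
$$\hat\phi(\xi+k\cdot\nu')\ge\phi(x_i+k\cdot\nu)-\eps,\qquad k\in\K.$$
Therefore
$$(\Delta_{\nu'}\hat\phi)(\xi)\ge(\Delta_\nu\phi)(x_i)-J\eps=f(\hat\phi(\xi),a_*)-J\eps.$$
The resulting inequality also holds at the remaining points $\xi$, since there $\hat\phi(\xi)=-1$. Now take any $a\in A$ with $a>a_+(\nu')$, and apply Lemma \ref{slide}(ii) to $\hat\phi$ and the wave at $(a,\nu')$. We obtain $a_*-a\le C_0J\eps$. Letting $a$ decrease to $a_+(\nu')$ completes the proof.
\end{proof}

\section{Arcs of Supersolutions}

Fix $\nu$, and put $\Lambda=\Lambda(\nu)$ and $G=\Z^d/\Lambda$. We identify $\Lambda$-periodic functions on $\Z^d$ with functions on $G$, so that $\Delta$ acts on the latter. The space $[-1,1]^G$ carries the pointwise order and the product topology, in which it is compact and metrizable. The shifts are the maps $Y\mapsto Y(\cdot+n)$.

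\begin{proposition}\label{arc}
Let $\phi$ be a standing wave in the direction $\nu$ at $a_*=a_+(\nu)$. Then there is a compact, connected, totally ordered, shift-invariant set $\Gamma\subseteq[-1,1]^G$ such that
\begin{equation}\label{super}
\Delta Y\le f(Y,a_*)\qquad\text{for every }Y\in\Gamma.
\end{equation}
Moreover, $\Gamma$ contains an element $q$ of the form $q(n)=\lim_j\phi(\xi_j+n\cdot\nu)$, where $\xi_j$ is a bounded sequence.
\end{proposition}

\begin{proof}
Take $\eps_j\downarrow0$ and put $\eta_j=\sqrt{\eps_j}$. Let $\psi_j$ be the wave at $a_*+\eps_j$. Its speed is positive, so it is continuous and
\begin{equation}\label{psij}
\Delta_\nu\psi_j\le f(\psi_j,a_*)+M\eps_j.
\end{equation}
By Lemma \ref{slide}(i), we may translate $\psi_j$ so that $w_j=\psi_j+\eta_j-\phi$ is nonnegative and vanishes at a point $\xi_j$. At this point
$$0\le(\Delta_\nu w_j)(\xi_j)\le f(\phi(\xi_j)-\eta_j,a_*)-f(\phi(\xi_j),a_*)+M\eps_j.$$
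If $|\xi_j|\to\infty$ along a subsequence, then $|\phi(\xi_j)|\to1$, and the right side is eventually at most $-m\eta_j+M\eps_j<0$. So the sequence $\xi_j$ is bounded.

On all of $\R$ we have $\Delta_\nu w_j\le Mw_j+M(\eta_j+\eps_j)$. Since $w_j\ge0$, it follows that
$$J_kw_j(\xi+k\cdot\nu)\le(J+M)w_j(\xi)+M(\eta_j+\eps_j),\qquad k\in\K.$$
By induction on $|n|$ we get $w_j(\xi_j+n\cdot\nu)\to0$ for each $n$. Along a subsequence, $\psi_j(\xi_j+n\cdot\nu)$ and $\phi(\xi_j+n\cdot\nu)$ therefore have a common limit $q(n)$ for all $n$.

Let $\Gamma_j$ be the closure in $[-1,1]^G$ of the curve $s\mapsto(\psi_j(s+n\cdot\nu))_{n\in G}$, $s\in\R$. It is compact, connected, totally ordered and shift-invariant. Along a further subsequence, $\Gamma_j$ converges in the Hausdorff metric to a set $\Gamma$, which inherits these four properties and contains $q$. The inequality \eqref{super} follows from \eqref{psij}.
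\end{proof}

\begin{lemma}\label{param}
Let $p^-\le p^+$ be elements of $\Gamma$ with $\ell=\sum_{n\in G}(p^+(n)-p^-(n))<\infty$. Then there is a nonincreasing path $Y_s\in\Gamma$, $0\le s\le\ell$, with
$$Y_0=p^+,\qquad Y_\ell=p^-,\qquad \|Y_s-Y_{s'}\|_{\ell^1(G)}=|s-s'|.$$
\end{lemma}

\begin{proof}
Let $\Gamma'=\{Y\in\Gamma\;|\;p^-\le Y\le p^+\}$. As $\Gamma$ is totally ordered, $\Gamma'$ is the image of $\Gamma$ under the continuous map $Y\mapsto\max\{p^-,\min\{Y,p^+\}\}$. So $\Gamma'$ is connected. The function $Y\mapsto\sum_n(p^+(n)-Y(n))$ is continuous on $\Gamma'$ by dominated convergence, and it strictly reverses the order. Hence it is a bijection onto $[0,\ell]$, and its inverse is the required path.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{degenerate}]
Assume (c). Apply Lemma \ref{slide}(ii) with $\delta=0$, taking for $\psi$ the continuous standing wave and for $\phi$ a standing wave at $a_+(\nu)$. This gives (a). By the symmetry noted in Section 2, it remains only to prove that (a) implies (c).

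Scale $\nu$ so that $\Z^d\cdot\nu=\Z$, and identify $G$ with $\Z$ by means of $n\mapsto n\cdot\nu$. Take $\Gamma$ and $q$ from Proposition \ref{arc}, where now $a_*=a_0$. The sequence $q$ is nondecreasing, has limits $\pm1$, and solves $\Delta q=f(q,a_0)$. Lemma \ref{param} gives a path $Y_s$, $0\le s\le2$, from $q(\cdot+1)$ down to $q$. Put
$$R_s(n)=f(Y_s(n),a_0)-(\Delta Y_s)(n)\ge0,\qquad
Q(Y)=\frac14\sum_{n\in\Z}\sum_{k\in\K}J_k\bigl(Y(n+k\cdot\nu)-Y(n)\bigr)^2.$$
Along the path $Q$ is finite and absolutely continuous. Its derivative is $-\sum_n(\Delta Y_s)(n)\dot Y_s(n)$, where the dot denotes $d/ds$. Since $\dot Y_s\le0$ and $Q$ is shift-invariant,
$$\int_0^2\sum_nR_s(n)|\dot Y_s(n)|\,ds=\sum_n\int_{q(n)}^{q(n+1)}f(u,a_0)\,du+Q(Y_0)-Q(Y_2)=0.$$
So $Y_s(n)$ is constant on every $s$-interval on which $R_s(n)>0$.

Suppose that $R_{s_0}(n)>0$. As $s$ increases from $s_0$, and for as long as $R_s(n)$ stays positive, $Y_s(n)$ is constant and the other coordinates do not increase. Hence $R_s(n)$ does not decrease. By continuity it stays positive up to and including $s=2$, which is impossible since $q$ is a solution. Thus every $Y_s$ is a solution. The formula $\phi(n+t)=Y_{2-2t}(n)$, for $n\in\Z$ and $0\le t\le1$, now defines a continuous standing wave.
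\end{proof}

\section{An Action of the Lattice on the Interval}

Put $L=(J+M)/\min_kJ_k$. By an {\bf action} we mean a family $T=\{T_n\}_{n\in\Z^d}$ of increasing homeomorphisms of $[-1,1]$ such that $T_{n+n'}=T_nT_{n'}$, and such that $T_k$ has Lipschitz constant at most $L$ for each $k\in\K$. With an action we associate the functions
$$g(x)=\sum_{k\in\K}J_k(T_kx-x),\qquad
E_k(x,y)=\int_{-1}^xT_kt\,dt+\int_{-1}^yT_{-k}t\,dt-xy+1.$$
The function $E_k$ is the defect in Young's inequality. Its gradient
\begin{equation}\label{grad}
\nabla E_k(x,y)=(T_kx-y,\;T_{-k}y-x)
\end{equation}
is Lipschitz and vanishes on the graph $y=T_kx$. As $E_k(-1,-1)=0$, the function $E_k$ itself vanishes on this graph. Since $T_{-k}$ has slope at least $1/L$, we get
\begin{equation}\label{coercive}
E_k(x,y)=\int_{T_kx}^y(T_{-k}t-x)\,dt\ge\frac{(y-T_kx)^2}{2L}.
\end{equation}
Directly from the definitions, $\int_{-1}^xg=\frac12\sum_kJ_kE_k(x,x)$. Hence
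\begin{equation}\label{mean}
\int_{-1}^xg(t)\,dt=0\quad\text{if $x$ is fixed by every $T_n$, and in particular if }x=1.
\end{equation}

\begin{lemma}\label{action}
If $c(a,\nu)=0$, then there is an action with the following property. Whenever $n\cdot\nu>0$ and $x\in[-1,1]$, the interval $I=[T_{-n}x,T_nx]$ contains $x$, and
\begin{equation}\label{interp}
\min_If(\cdot,a)\le g(x)\le\max_If(\cdot,a),\qquad |g(x)-f(x,a)|\le M|I|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be a standing wave. We fill in its jumps by setting
$$\phi(\xi,t)=(1-t)\phi(\xi-)+t\phi(\xi),\qquad \xi\in\R,\quad 0\le t\le1.$$
This function is nondecreasing for the lexicographic order on pairs $(\xi,t)$, and its values cover $(-1,1)$. Let $\tilde f$ agree with $f(\cdot,a)$ on the closure of the range of $\phi$, and be affine on each interval $[\phi(\xi-),\phi(\xi)]$. It has Lipschitz constant at most $M$. The function $\xi\mapsto\phi(\xi-)$ also solves \eqref{wp} with $c=0$, and therefore
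\begin{equation}\label{filled}
\sum_kJ_k\phi(\xi+k\cdot\nu,t)=J\phi(\xi,t)+\tilde f(\phi(\xi,t)).
\end{equation}
Subtract two instances of \eqref{filled}, with $(\xi,t)\le(\xi',t')$. All the differences on the left are nonnegative, so for $k\in\K$
$$0\le\phi(\xi'+k\cdot\nu,t')-\phi(\xi+k\cdot\nu,t)\le L\bigl(\phi(\xi',t')-\phi(\xi,t)\bigr).$$
Thus the rule $T_n\phi(\xi,t)=\phi(\xi+n\cdot\nu,t)$ is well defined, first for $n\in\K$ and then for all $n$ by composition. Extended by continuity to $[-1,1]$, it gives an action, and $g=\tilde f$ by \eqref{filled}.

If $x=\phi(\xi,t)$ and $n\cdot\nu>0$, then $T_{-n}x\le\phi(\xi-)\le x\le\phi(\xi)\le T_nx$. So $g(x)$ is obtained by linear interpolation of $f(\cdot,a)$ between two points of $I$, which gives \eqref{interp}. The cases $x=\pm1$ follow by continuity.
\end{proof}

\begin{proposition}\label{limit}
Suppose that $\nu_j\to\nu\ne0$ and $a_j\to a_*$, with $c(a_j,\nu_j)=0$. Suppose also that $\tau\in\Lambda=\Lambda(\nu)$ satisfies $\tau\cdot\nu_j>0$ for every $j$. Then there is an action with the following properties.
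\begin{itemize}
\item[(a)] $T_nx>x$ whenever $n\cdot\nu>0$ and $|x|<1$.
\item[(b)] $|g(x)-f(x,a_*)|\le C_1|T_\tau x-x|^2$ on $[-1,1]$, for some constant $C_1$.
\item[(c)] Let $\mathcal F=\{x\in(-1,1)\;|\;T_nx=x\text{ for all }n\in\Lambda\}$. There is a standing wave $\phi$ in the direction $\nu$ at $a_*$ which takes its values in $\mathcal F$ and satisfies $\phi(\xi+n\cdot\nu)=T_n\phi(\xi)$.
\end{itemize}
\end{proposition}

\begin{proof}
Lemma \ref{action} gives an action $T^j$ for each $j$. By the Arzel\`a--Ascoli theorem, a subsequence converges to an action $T$, uniformly for each $n$. For this action, the conclusions of Lemma \ref{action} hold with $a=a_*$ for every $n$ with $n\cdot\nu>0$, and also for $n=\tau$. Since $|x-T_{-\tau}x|\le L^{|\tau|}|T_\tau x-x|$, we obtain (b).

To prove (a), suppose that $n\cdot\nu>0$ and $T_nx=x$ for some $x\in(-1,1)$. For $k\in\K$ and large $N$ we have $(Nn\mp k)\cdot\nu>0$, and so $T_{\pm k}x\le T_{Nn}x=x$. Hence $x$ is fixed by the whole action. By \eqref{mean}, the integral of $g$ vanishes over each of the invariant intervals $(-1,x)$ and $(x,1)$. On at least one of them $f(\cdot,a_*)$ has a strict sign. For $y$ in that interval, $[T_{-n}y,T_ny]$ is a compact subset of it. So $g$ has the same strict sign there by \eqref{interp}, a contradiction.

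For (c), fix $e\in\Z^d$ with $e\cdot\nu>0$. By (a), we have $T_n0<T_e0<1$ for all $n\in\Lambda$. Thus $x_*=\sup_{n\in\Lambda}T_n0$ lies in $(-1,1)$, and it belongs to $\mathcal F$. The set $\mathcal F$ is closed in $(-1,1)$, and it is invariant because the maps $T_n$ commute. Define
$$\phi(\xi)=\inf\{T_nx_*\;|\;n\cdot\nu>\xi\}.$$
This function is nondecreasing and right-continuous, and $\phi(\xi+n\cdot\nu)=T_n\phi(\xi)$. By (a), its values lie in $(-1,1)$, hence in $\mathcal F$. Again by (a), $T_{Ne}x_*\to\pm1$ as $N\to\pm\infty$, so $\phi$ is a front. Finally $\Delta_\nu\phi=g(\phi)=f(\phi,a_*)$, since (b) shows that $g=f(\cdot,a_*)$ on $\mathcal F$.
\end{proof}

\section{The Proof of Theorem \ref{main}}

The following rigidity statement is the central step.

\begin{proposition}\label{rigid}
In the setting of Proposition \ref{limit}, assume that $a_*=a_+(\nu)$. Then $T_\tau$ is the identity, and $a_*=a_0$.
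\end{proposition}

\begin{proof}
If $T_\tau$ is the identity, then $g=f(\cdot,a_*)$ by Proposition \ref{limit}(b), and $a_*=a_0$ by \eqref{mean}. So suppose that $T_\tau x_1\ne x_1$ for some $x_1\in(-1,1)$. We derive a contradiction in three steps.

\medskip\noindent\emph{Step 1: a path of finite length.}
Apply Proposition \ref{arc} to the standing wave $\phi$ of Proposition \ref{limit}(c). The resulting element of $\Gamma$ has the form $q(n)=T_nx_0$, where $x_0=\lim\phi(\xi_j)$. We have $x_0\in\mathcal F$, because $\xi_j$ is bounded. Let $O\subseteq\mathcal F$ be the closure in $(-1,1)$ of the orbit $\{T_nx_0\}$. It is invariant and accumulates at both $-1$ and $1$. Since $\Gamma$ is closed and shift-invariant, it contains $(T_ny)_{n\in G}$ for every $y\in O$.

As $x_1\notin\mathcal F$, it lies in a component $(\alpha,\beta)$ of $(-1,1)\setminus O$, with $\alpha,\beta\in O$. Put
$$p^-(n)=T_n\alpha,\qquad p^+(n)=T_n\beta,\qquad n\in G.$$
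Both $p^-$ and $p^+$ lie in $\Gamma$. The intervals $(p^-(n),p^+(n))$ are components of $(-1,1)\setminus O$. By Proposition \ref{limit}(a) they are distinct, and hence disjoint, for distinct $n\in G$. Therefore
$$\ell=\sum_{n\in G}(p^+(n)-p^-(n))\le2.$$
Lemma \ref{param} provides a nonincreasing path $Y_s\in\Gamma$ from $p^+$ to $p^-$, parameterized by arc length in $\ell^1(G)$.

\medskip\noindent\emph{Step 2: the excess.}
For $Y\in[-1,1]^G$ with $p^-\le Y\le p^+$, define
$$H(Y)=\frac12\sum_{n\in G}\sum_{k\in\K}J_kE_k(Y(n),Y(n+k))\ge0.$$
Each $E_k$ vanishes, together with its gradient, at $(p^+(n),p^+(n+k))$. Hence $H(p^+)=0$, and the sum converges because $p^+-Y\in\ell^1(G)$. Apply Taylor's formula to each term, using \eqref{grad} and the symmetry $J_k=J_{-k}$. For $Y$ and $Y'$ between $p^-$ and $p^+$ we obtain
\begin{equation}\label{taylor}
H(Y')\le H(Y)+\sum_{n\in G}h_n(Y)\bigl(Y'(n)-Y(n)\bigr)+C_2\|Y'-Y\|_{\ell^1}^2,
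\end{equation}
where $C_2$ is a constant and
$$h_n(Y)=\sum_kJ_k\bigl(T_kY(n)-Y(n+k)\bigr)=g(Y(n))-(\Delta Y)(n).$$

By \eqref{coercive}, we have $|T_kY(n)-Y(n+k)|\le C_3H(Y)^{1/2}$ for all $n\in G$ and $k\in\K$, with a constant $C_3$. Write $\tau$ as a sum of $|\tau|$ elements of $\K$, and apply this estimate along the corresponding chain of sites from $n$ to $n+\tau$. The maps $T_k$ are Lipschitz and $Y(n+\tau)=Y(n)$. So there is a constant $C_4$, independent of $n$ and $Y$, such that
\begin{equation}\label{chain}
|T_\tau Y(n)-Y(n)|^2\le C_4H(Y).
\end{equation}
If in addition $Y\in\Gamma$, then \eqref{super}, Proposition \ref{limit}(b) and \eqref{chain} give
\begin{equation}\label{key}
h_n(Y)\ge g(Y(n))-f(Y(n),a_*)\ge-C_1C_4H(Y).
\end{equation}

\medskip\noindent\emph{Step 3: the Gronwall argument.}
Let $0\le s<s+\sigma\le\ell$. The difference $Y_{s+\sigma}-Y_s$ is nonpositive and has $\ell^1$ norm $\sigma$. So \eqref{taylor} and \eqref{key} yield
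$$H(Y_{s+\sigma})\le(1+C_1C_4\sigma)H(Y_s)+C_2\sigma^2.$$
Divide $[0,s]$ into $N$ equal parts and start from $H(Y_0)=0$. We find that $H(Y_s)\le C_2e^{C_1C_4s}s^2/N$ for every $N$. Thus $H(Y_s)=0$ for all $s$, and by \eqref{chain} the point $Y_s(0)$ is fixed by $T_\tau$. But $Y_s(0)$ moves continuously from $\beta$ to $\alpha$, so it takes the value $x_1$. This is the desired contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Fix $N$. If $\nu'$ is close to $\nu$ and $|n|\le N$, then $n\cdot\nu<0$ implies $n\cdot\nu'<0$. So Proposition \ref{modulus}, with the two directions interchanged, gives $a_+(\nu')\le a_+(\nu)+C/N$. This proves \eqref{cp}. If moreover $\nu'\in\Lambda^\perp$, then \eqref{signs} holds as well, and $a_+(\nu')\ge a_+(\nu)-C/N$. This proves (i).

Suppose that (ii) fails. By \eqref{cp}, there are $\nu_j\to\nu$ with $\nu_j\notin\Lambda^\perp$ and $a_j=a_+(\nu_j)\to a_+(\nu)$. Fix a basis of $\Lambda$. After passing to a subsequence, some basis vector or its negative, call it $\tau$, satisfies $\tau\cdot\nu_j>0$ for all $j$. Proposition \ref{rigid} then gives $a_+(\nu)=a_0$, contrary to hypothesis.

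We turn to (iii). If $a_-(\nu)=a_+(\nu)$, then both are continuous at $\nu$, by \eqref{cp} and the inequalities $a_-\le a_0\le a_+$. With (i) and (ii), this proves the statement about discontinuities. If $\nu$ is not rational, then $\Lambda^\perp$ has dimension at least two, and (i) shows that equality holds in \eqref{cp}. If $\nu$ is rational, then $\Lambda^\perp=\R\nu$, so every unit vector $\nu'\ne\nu$ near $\nu$ lies outside $\Lambda^\perp$. If also $a_-(\nu)<a_+(\nu)$, then $a_-(\nu)<a_0<a_+(\nu)$ by Proposition \ref{degenerate}. Both inequalities in \eqref{cp} are then strict by (ii).
\end{proof}

\section{Complex Standing Waves: The Proof of Theorem \ref{entire}}

Throughout this section $\nu$ is rational, and scaled so that $\Z^d\cdot\nu=\Z$. We identify $G$ with $\Z$, and $|n|$ now denotes the absolute value. We assume that $f(\cdot,a_0)$ extends to a meromorphic function $F$ on $\C$, which then satisfies $F(\bar z)=\overline{F(z)}$. The equation $\Delta u=F(u)$ can be written as
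\begin{equation}\label{complex}
\sum_{k\cdot\nu\ne0}J_k\,u(n+k\cdot\nu)=P(u(n)),\qquad P(z)=F(z)+\kappa z.
\end{equation}
Let $\X$ be the space of sequences $u:\Z\to\C$ with $u(\pm\infty)=\pm1$, with the supremum metric. It is an affine space modeled on $c_0=c_0(\Z,\C)$. Let $\ZZ\subseteq\X$ be the set of solutions of \eqref{complex} whose values avoid the poles of $F$, and define
$$\Omega=\{u\in\ZZ\;|\;u\text{ is not isolated in }\ZZ,\text{ and }\im u(n)>0\text{ for all }n\}.$$
We show that a continuous standing wave forces $\Omega$ to be nonempty, and that this is possible only if $P$ preserves the upper half plane.

Fix discs $B_\pm$ centered at $\pm1$, and $\mu>0$, such that $F$ is holomorphic with $\re F'\ge\mu$ on $B_\pm$. Put
$$R=\max_{k\in\K}|k\cdot\nu|,\qquad \lambda=\Bigl(\frac{\kappa}{\kappa+\mu}\Bigr)^{1/R}<1.$$

\begin{lemma}\label{maxp}
Let $y:\Z\to\R$ tend to zero at $\pm\infty$ and satisfy $\Delta y=Vy$, where $V$ is real and $V(n)>0$ for $|n|>N$. If $y(n)\ge0$ for $|n|\le N$, then either $y>0$ everywhere or $y=0$ identically.
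\end{lemma}

\begin{proof}
A negative minimum would occur at some $|n|>N$, and there $\Delta y\ge0>Vy$. So $y\ge0$. If $y(n)=0$, then $(\Delta y)(n)=0$, and hence $y(n+k\cdot\nu)=0$ for all $k\in\K$. The numbers $k\cdot\nu$ generate $\Z$.
\end{proof}

\begin{lemma}\label{local}
Let $u\in\ZZ$. There are a neighborhood $\mathcal U$ of $u$ in $\ZZ$ and numbers $N$ and $C$ such that the following hold.
\begin{itemize}
\item[(a)] Every $v\in\mathcal U$ satisfies $|v(n)-\sgn n|\le C\lambda^{|n|}$.
\item[(b)] If $v\in\mathcal U$ and $\im v(n)>0$ for $|n|\le N$, then $\im v(n)>0$ for all $n$.
\item[(c)] The operator $\Delta-F'(u)$ is Fredholm of index zero on $c_0$. If $u$ is not isolated in $\ZZ$, there is a nonconstant holomorphic map $U$ from a disc about $0\in\C$ into $\X$, with values in $\ZZ$ and with $U(0)=u$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $N$ and a bounded neighborhood $\mathcal U$ so that $v(n)\in B_\pm$ whenever $v\in\mathcal U$ and $\pm n>N$. Put $w=v-1$. For $n>N$ we have $F(v(n))=V(n)w(n)$, where $V(n)=\int_0^1F'(1+tw(n))\,dt$ has real part at least $\mu$. Hence \eqref{complex} gives
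$$(\kappa+\mu)|w(n)|\le\kappa\sup_{n'\ge n-R}|w(n')|,\qquad n>N.$$
Iterating this inequality, and arguing in the same way at $-\infty$, we get (a).

The sequence $y=\im v$ satisfies $\Delta y=Vy$, where now $V(n)=\im F(v(n))/y(n)$, or $V(n)=F'(v(n))$ if $y(n)=0$. For $|n|>N$, the number $V(n)$ is the average of $\re F'$ over the vertical segment from $\re v(n)$ to $v(n)$. So $V(n)\ge\mu$ there, and Lemma \ref{maxp} gives (b).

The map $v\mapsto\Delta v-F(v)$ is holomorphic from a neighborhood of $u$ in $\X$ into $c_0$. Its derivative $\Delta-F'(u)$ is a compact perturbation of $\Delta-V_\infty$, where $V_\infty(n)$ equals $F'(1)$ for $n\ge0$ and $F'(-1)$ for $n<0$. The latter operator is strictly diagonally dominant, hence invertible. This gives the Fredholm property. By the Lyapunov--Schmidt reduction, $\ZZ$ is near $u$ the image of an analytic subset of a finite-dimensional ball under a holomorphic embedding. By the local parameterization theorem for analytic sets \cite{Chirka}, every nonisolated point of such a set is the center of a nonconstant holomorphic disc in the set. This proves (c).
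\end{proof}

\begin{lemma}\label{nonempty}
If there is a continuous standing wave $\phi$ in the direction $\nu$ at $a_0$, then $\Omega\ne\emptyset$.
\end{lemma}

\begin{proof}
Translate $\phi$ so that $\phi(s)>\phi(0)$ for $s>0$, and put $u_s(n)=\phi(n+s)$. Then $u_s\in\ZZ$ and $u_s\to u_0$ as $s\downarrow0$. Also $u_s\ge u_0$ and $u_s\ne u_0$ for $s>0$. Let $\mathcal L=\Delta-F'(u_0)$, and take $N$ as in the proof of Lemma \ref{local} for $u=u_0$.

The unit vectors $v_s=(u_s-u_0)/\|u_s-u_0\|$ satisfy $\mathcal Lv_s\to0$. Since $\mathcal L$ is Fredholm, a subsequence converges to a unit vector $v\ge0$ in its kernel. By Lemma \ref{maxp} we have $v>0$. If $w$ is any real element of the kernel, let $t=\max_{|n|\le N}w(n)/v(n)$. Then $tv-w$ is nonnegative for $|n|\le N$ and has a zero, so $w=tv$ by Lemma \ref{maxp}. As $\mathcal L$ is real, its complex kernel is spanned by $v$.

The Lyapunov--Schmidt reduction now gives a holomorphic curve $U(\zeta)=u_0+\zeta v+O(\zeta^2)$ in $\X$ and a scalar holomorphic function $b$, such that $\ZZ$ coincides near $u_0$ with $\{U(\zeta)\;|\;b(\zeta)=0\}$. Since $u_0$ is not isolated, $b$ vanishes identically. For small $\eta>0$ we have $\im U(i\eta)(n)>0$ for $|n|\le N$, and hence for all $n$ by Lemma \ref{local}(b). Thus $U(i\eta)\in\Omega$.
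\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{entire}]
We begin with the meromorphic statement. Suppose that $a_-(\nu)=a_+(\nu)$. Then $\Omega\ne\emptyset$ by Proposition \ref{degenerate} and Lemma \ref{nonempty}. Assume, for a contradiction, that $\im P<0$ on some open disc $B$ in the upper half plane which contains no pole. Let $z_0$ be its center. By \eqref{complex}, no element of $\Omega$ takes a value in $B$. We use an argument of Phragm\'en--Lindel\"of type on $\Omega$.

The Green's function
$$\Theta(z)=\log\Bigl|\frac{z-\bar z_0}{z-z_0}\Bigr|$$
is bounded and continuous on $\{\im z\ge0\}\setminus B$. It vanishes on $\R$, and it is positive and harmonic for $\im z>0$, $z\ne z_0$. Fix $\rho$ with $1<\rho<\lambda^{-1/2}$. For sequences $u$ with values in $\{\im z\ge0\}\setminus B$, put
$$W(u)=\sum_{n\in\Z}2^{-|n|}\Theta(u(n))^2,\qquad
\Pi(u)=\sum_{n\in\Z}\rho^{|n|}\re\sqrt{-i\,(u(n)-\sgn n)},$$
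with the principal square root. The function $W$ is bounded and continuous. The numbers under the root have nonnegative real part, and so
\begin{equation}\label{penalty}
\Pi(u)\ge\frac1{\sqrt2}\sum_n\rho^{|n|}|u(n)-\sgn n|^{1/2}.
\end{equation}
By Lemma \ref{local}(a), the series for $\Pi$ converges locally uniformly on $\Omega$. Since $W>0$ on $\Omega$, we can choose $\eps>0$ such that
$$S=\sup_\Omega\,(W-\eps\Pi)>0.$$

We claim that this supremum is attained. Along a maximizing sequence $u_j$ the values $\Pi(u_j)$ are bounded. So \eqref{penalty} gives $|u_j(n)-\sgn n|\le C\rho^{-2|n|}$, and a subsequence converges in $\X$ to some $u$. By \eqref{complex} the numbers $P(u_j(n))$ are bounded, so no $u(n)$ is a pole. Hence $u\in\ZZ$. Being a limit of nonisolated points, $u$ is not isolated. Its values lie in $\{\im z\ge0\}\setminus B$, and Fatou's lemma gives
$$W(u)-\eps\Pi(u)\ge S>0.$$
If some $u(n)$ were real, then the imaginary part of \eqref{complex} would show that all the $u(n+k\cdot\nu)$ are real. Then $u$ would be real, and $W(u)=0$, which is false. So $u\in\Omega$, and the claim is proved.

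Let $U$ be a nonconstant holomorphic disc in $\ZZ$ with $U(0)=u$, as in Lemma \ref{local}(c). None of its points is isolated in $\ZZ$. By Lemma \ref{local}(b), we may shrink it so that it lies in $\Omega$. Then $\Pi(U(\zeta))$ is harmonic in $\zeta$, and so is each function $\Theta(U(\zeta)(n))$. At least one of the latter is nonconstant, because a nonconstant coordinate of $U$ is an open map. Hence the mean of $W\circ U$ over a small circle about $0$ is strictly greater than $W(u)$, while the mean of $\Pi\circ U$ equals $\Pi(u)$. This contradicts the maximality of $u$. We conclude that $\im P\ge0$ in the upper half plane, away from the poles.

Now let $F$ be entire, and suppose again that $a_-(\nu)=a_+(\nu)$ for a rational $\nu$. Write $P(z)=\sum_{j\ge0}b_jz^j$, with real coefficients. For $j\ge1$ and $t>0$,
$$b_jt^j=\frac2\pi\int_0^\pi\im P(te^{i\theta})\sin j\theta\,d\theta.$$
Since $\im P\ge0$ and $|\sin j\theta|\le j\sin\theta$ on $[0,\pi]$, we get $|b_j|t^j\le jb_1t$ for all $t>0$. So $P$ and $F$ are affine, which is incompatible with \eqref{normal}. Therefore $a_-(\nu)<a_+(\nu)$. The remaining assertions follow from Proposition \ref{degenerate} and Theorem \ref{main}(iii).
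\end{proof}

\section{Genericity: The Proof of Theorem \ref{generic}}

For $\gamma\in C^2_+$ the family $\gamma f_0$ is normal. We write $c^\gamma$, $a_0^\gamma$ and $a_\pm^\gamma$ for the associated quantities in a fixed rational direction $\nu$, scaled so that $\Z^d\cdot\nu=\Z$. By Theorem \ref{main}(iii), the set in question is
$$\mathcal G=\{\gamma\in C^2_+\;|\;a_-^\gamma<a_+^\gamma\}.$$

\begin{proof}[\bf Proof of Theorem \ref{generic}]
We first show that $\mathcal G$ is open. Let $\gamma\in\mathcal G$ and put $b=a_+^\gamma$. By Proposition \ref{degenerate}, we may fix $a$ with $a_0^\gamma<a<b$. Let $\phi$ be a standing wave for $\gamma f_0$ at $b$. For $\tilde\gamma$ near $\gamma$ we have $a_0^{\tilde\gamma}<a$, and so $c^{\tilde\gamma}(a)\ge0$. We also have
$$\Delta_\nu\phi\ge\tilde\gamma(\phi)f_0(\phi,b)-\delta,\qquad \delta=\|\gamma-\tilde\gamma\|_\infty\max_u|f_0(u,b)|.$$
The constants in \eqref{const}, for $A=[a,b]$, can be chosen uniformly for $\tilde\gamma$ near $\gamma$. If $c^{\tilde\gamma}(a)>0$, then Lemma \ref{slide}(ii) gives $b-a\le C_0\delta$, which is false for small $\delta$. So the pinning interval of $\tilde\gamma f_0$ contains the distinct points $a$ and $a_0^{\tilde\gamma}$, and $\tilde\gamma\in\mathcal G$.

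To prove density, take any $\gamma\in C^2_+$, put $a=a_0^\gamma$, and let $\phi$ be a standing wave for $\gamma f_0$ at $a$. All the shifts $k\cdot\nu$ are integers, so $\phi(\lfloor\xi\rfloor)$ is also a standing wave. Its values accumulate only at $\pm1$. Choose a smooth function $\chi\ge0$, not identically zero, supported in a subinterval of $(-1,1)$ which contains neither $a$ nor any of these values. Let $\tilde\gamma=\gamma+t\chi$ with $t>0$. The same step function is a standing wave for $\tilde\gamma f_0$ at $a$, so $c^{\tilde\gamma}(a)=0$ by the uniqueness of the speed. However,
$$\int_{-1}^1\tilde\gamma(u)f_0(u,a)\,du=t\int_{-1}^1\chi(u)f_0(u,a)\,du\ne0,$$
and so $a\ne a_0^{\tilde\gamma}$. Thus $\tilde\gamma\in\mathcal G$ for every $t>0$, and $\mathcal G$ is dense. The last assertion of the theorem follows because there are only countably many rational unit vectors.
\end{proof}

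\end{document}
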